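\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=3.30cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\Hess}{\mathrm{Hess}}

\begin{document}
\title[Stable minimal hypersurfaces in a halfspace]{Rigidity and ends of stable minimal hypersurfaces in a halfspace}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in every dimension, a complete two--sided stable minimal hypersurface immersed in a Euclidean halfspace is a hyperplane, with no assumption of properness or volume growth. The proof rests on a local form of the harmonic function argument that counts the ends of stable hypersurfaces and solitons.
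\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

In this paper a \textsl{minimal hypersurface} is a connected, two--sided isometric immersion $x:\Sigma^m\to\R^{m+1}$, $m\geq3$, without boundary and with zero mean curvature. We write $\nu$ for a unit normal, $AY=-\overline\nabla_Y\nu$ for the shape operator and $\A$ for the second fundamental form. The distance $d$ and the balls $B_R(p)$ are always intrinsic. Given $\delta>0$, an open set $U\subset\Sigma$ is \textsl{$\delta$--stable} if
\begin{equation}\label{Stab}
\delta\int_\Sigma|\A|^2\varphi^2\leq\int_\Sigma|\nabla\varphi|^2\qquad\forall\,\varphi\in \mathrm{Lip}_c(U).
\end{equation}
The case $\delta=1$ is the usual stability, and the \textsl{index} of $\Sigma$ is the Morse index of $-\Delta-|\A|^2$.

We are interested in complete minimal hypersurfaces that lie on one side of a hyperplane. Three families of examples show what can be expected.

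\begin{example}(Graphs and area minimizers)\label{ExGraph}
E. Bombieri, E. De Giorgi and M. Miranda, \cite{BDM}, proved that an entire minimal graph in a halfspace is a hyperplane, whatever the dimension. E. Bombieri and E. Giusti, \cite{BG}, extended this to area minimizing boundaries. Without the halfspace there are non--flat complete area minimizing hypersurfaces for every $m\geq7$; see \cite{BDG}.
\end{example}

\begin{example}(The catenoid)\label{ExCat}
For $m\geq3$ the catenoid lies between two parallel hyperplanes. It has index one and it is $\frac{m-2}{m}$--stable; see L.--F. Tam and D. Zhou, \cite{TZ}.
\end{example}

\begin{example}(Non--proper immersions)\label{ExNad}
E. Calabi asked whether a complete minimal hypersurface can be bounded, and whether a non--flat one can have a bounded coordinate function; see \cite{CM1} for the history. L. Jorge and F. Xavier, \cite{JX}, constructed a non--flat complete minimal surface in a slab of $\R^3$, and N. Nadirashvili, \cite{Nad}, a bounded one. Products with $\R^{m-2}$ give examples in a slab in all dimensions.
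\end{example}

This leads to the halfspace problem for stable hypersurfaces: \emph{must a complete stable minimal hypersurface contained in a halfspace be flat?} In low dimensions the answer comes from the stable Bernstein theorem, which needs no halfspace. That theorem is classical for surfaces, \cite{dCP}, \cite{FCS}, \cite{Pog}, and it was proved for $m=3,4,5,6$ in \cite{CL}, \cite{CLMS}, \cite{Maz}, \cite{HLW}, respectively. It is false for $m\geq7$.

In those dimensions the best result we know is due to T. H. Colding and W. P. Minicozzi, \cite[Theorem 0.7]{CM2}; see also \cite[Theorem 9.1]{CM3}. They prove that a complete, \emph{properly} immersed, stable minimal hypersurface is a hyperplane if the \emph{absolute value} of its height grows \emph{sublinearly}. A main step is to show that such a hypersurface has Euclidean volume growth, and for this both properness and the two--sided bound are used. To our knowledge the halfspace problem has remained open for $m\geq7$, even for proper immersions, and so has the existence of bounded complete stable examples.

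From now on we fix
\begin{equation}\label{Delta}
\delta>\Big(\frac{m-1}{m}\Big)^2,
\end{equation}
so that stable hypersurfaces are included. Our first theorem solves the problem.

\begin{thm}\label{MainA}
There is $\varepsilon_*=\varepsilon_*(m,\delta)>0$ with the following property. Let $x:\Sigma^m\to\R^{m+1}$ be a complete $\delta$--stable minimal hypersurface, and suppose that for some unit vector $e$ and some $o\in\Sigma$
\begin{equation}\label{Growth}
\liminf_{d(o,p)\to\infty}\frac{\langle x(p),e\rangle}{d(o,p)}\geq-\varepsilon_*.
\end{equation}
Then $\Sigma$ is a hyperplane. In particular, hyperplanes are the only complete stable minimal hypersurfaces contained in a halfspace.
\end{thm}

\begin{remark}
Since $|x(p)-x(o)|\leq d(o,p)$, Theorem \ref{MainA} contains the rigidity theorem of \cite{CM2}. The height is now bounded from one side only, it may decrease linearly, and the immersion need not be proper. It also follows that the phenomena of Example \ref{ExNad} never occur for stable hypersurfaces.
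\end{remark}

Theorem \ref{MainA} is a consequence of a local estimate.

\begin{thm}\label{MainB}
There are constants $\varepsilon,C>0$, depending only on $m$ and $\delta$, with the following property. Let $x:\Sigma^m\to\R^{m+1}$ be a minimal hypersurface and let $B_R(o)\subset\subset\Sigma$ be $\delta$--stable. Suppose that $h=\langle x,e\rangle+a$ is positive on $B_R(o)$, where $|e|=1$ and $a\in\R$. Then
\begin{equation}\label{GradEst}
|\nabla h|(o)\leq C\,\frac{h(o)}{R}.
\end{equation}
If moreover $h(o)\leq\varepsilon R$, then
\begin{equation}\label{CurvEst}
|\A|\leq C\,\frac{h(o)}{R^2}\qquad\text{on }B_{R/C}(o).
\end{equation}
\end{thm}

\begin{remark}
The sheeting theorems of R. Schoen and L. Simon, \cite{SS}, and of C. Bellettini, \cite{Bel}, control the curvature of a stable hypersurface close to a hyperplane, with a smallness threshold that depends on an area bound. No area bound appears in Theorem \ref{MainB}. In this respect it resembles the one--sided curvature estimate for embedded minimal disks in $\R^3$; see \cite{CM1}.
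\end{remark}

The method comes from the study of topology at infinity. D. Impera and M. Rimoldi, \cite{IR}, approach the ends of a stable translating soliton as follows: a Sobolev inequality turns two ends into a harmonic function of finite energy, and the Bochner formula, together with stability, shows that this function cannot exist. For minimal hypersurfaces the scheme is due to H.--D. Cao, Y. Shen and S. Zhu, \cite{CSZ}, who build on \cite{SY}; see also \cite{LT}. What makes it useful here is that finite energy replaces any information on volume.

We run this scheme inside a single ball and iterate it. The outcome, Lemma \ref{LemConn}, says that a stable ball cannot be divided into two substantial parts by a transition of small energy. We then show that, in a halfspace, a small flat piece of $\Sigma$ spreads into a whole sheet which is separated from the rest of $\Sigma$ by just such a transition. So this sheet is all there is.

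The same estimate determines the ends when the index is finite.

\begin{thm}\label{MainC}
Let $x:\Sigma^m\to\R^{m+1}$ be a complete minimal hypersurface of finite index contained in a halfspace. Then $x$ is proper and $|\A|\in L^m(\Sigma)$. Outside a compact set, $\Sigma$ consists of finitely many graphs of bounded functions, each defined on the exterior of a ball in the boundary hyperplane.
\end{thm}

Section \ref{SectBasic} contains the identities and standard facts that we need. The connectedness inequality is proved in Section \ref{SectConn}, and it is used in Section \ref{SectVol} to bound the volume of intrinsic balls. Theorems \ref{MainA} and \ref{MainB} are proved in Section \ref{SectRig}, and Theorem \ref{MainC} in Section \ref{SectTop}. We close with some observations on the extrinsic size of stable hypersurfaces.

\section{Basic equations}\label{SectBasic}

Unless otherwise stated, $C$ denotes a positive constant depending only on $m$ and $\delta$, which may change from line to line. We write $\D_s$ for the open ball of radius $s$ about the origin of $\R^m$, and $\omega_m$ for the volume of $\D_1$. On a minimal hypersurface we set
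\[
\sigma=\langle x,\nu\rangle,\qquad X=x-\sigma\nu .
\]

\begin{lemma}
Let $x:\Sigma^m\to\R^{m+1}$ be minimal, let $h=\langle x,e\rangle+a$ with $|e|=1$, and let $F$ and $v$ be smooth functions on $[0,\infty)$ and on $\Sigma$. Then
\begin{align}
&\nabla_YX=Y+\sigma AY,\qquad \dv X=m,\qquad\nabla\sigma=-AX,\label{EqX}\\
&\Hess\,h=\langle\nu,e\rangle\langle A\cdot,\cdot\rangle,\qquad\Delta h=0,\qquad|\nabla h|^2=1-\langle\nu,e\rangle^2,\label{Eqh}\\
&\Delta\big(F(|x|^2)\big)=2mF'+4|x|^2F''-4\sigma^2F''.\label{EqRad}
\end{align}
Moreover, the vector field $Z=\langle X,\nabla v\rangle\nabla v-\frac12|\nabla v|^2X$ satisfies
\begin{equation}\label{EqPoh}
\dv Z=\langle X,\nabla v\rangle\Delta v-\frac{m-2}{2}|\nabla v|^2+\sigma\langle A\nabla v,\nabla v\rangle.
\end{equation}
\end{lemma}

\begin{proof}
Differentiating $X=x-\sigma\nu$ and $\nabla h=e-\langle\nu,e\rangle\nu$, and using $\mathrm{tr}A=0$, gives \eqref{EqX} and \eqref{Eqh}. Equation \eqref{EqRad} follows from $\nabla|x|^2=2X$ and $|X|^2=|x|^2-\sigma^2$. In $\dv Z$ the two terms containing $\Hess\,v$ cancel, and what remains is
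\[
\langle X,\nabla v\rangle\Delta v+\langle\nabla_{\nabla v}X,\nabla v\rangle-\tfrac12|\nabla v|^2\dv X .
\]
By \eqref{EqX} this is \eqref{EqPoh}.
\end{proof}

The first two terms on the right of \eqref{EqRad} are the Laplacian in $\R^m$ of the radial function $F(|y|^2)$, evaluated at radius $|x|$.

We shall use the Sobolev inequality of J. Michael and L. Simon, \cite{MS}, in the form
\begin{equation}\label{Sob}
\Big(\int_\Sigma|\varphi|^{\frac{2m}{m-2}}\Big)^{\frac{m-2}{m}}\leq C\int_\Sigma|\nabla\varphi|^2\qquad\forall\,\varphi\in\mathrm{Lip}_c(\Sigma).
\end{equation}
We shall also use the following standard fact.
\begin{itemize}
\item[(G)] If $|\A|\leq1$ on $B_1(p)\subset\subset\Sigma$, then a neighborhood of $p$ is a graph over a disk of radius $r_0(m)$ in $T_p\Sigma$, with bounds on the derivatives of each order $k$ that depend only on $m$ and $k$.
\end{itemize}

Stability enters only through the next lemma, which is the local form of the Bochner argument of \cite{SY}, \cite{CSZ}, \cite{IR}. The threshold \eqref{Delta} is the usual one for this computation; it appears for instance in \cite{Ran}.

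\begin{lemma}\label{LemBoch}
Let $v$ be harmonic on a $\delta$--stable open set $U$, and let $w=|\nabla v|$. Then
\begin{equation}\label{Cacc}
\int_\Sigma|\nabla(w\varphi)|^2+\int_\Sigma|\A|^2w^2\varphi^2\leq C\int_\Sigma w^2|\nabla\varphi|^2\qquad\forall\,\varphi\in\mathrm{Lip}_c(U).
\end{equation}
\end{lemma}

\begin{proof}
By the Gauss equation and $\mathrm{tr}A=0$ we have $\mathrm{Ric}=-A^2\geq-\frac{m-1}{m}|\A|^2$. The refined Kato inequality gives $|\Hess\,v|^2\geq\frac m{m-1}|\nabla w|^2$ almost everywhere. Multiply the Bochner formula $\frac12\Delta w^2=|\Hess\,v|^2+\mathrm{Ric}(\nabla v,\nabla v)$ by $\varphi^2$ and integrate:
\[
\frac m{m-1}\int\varphi^2|\nabla w|^2\leq\frac{m-1}m\int|\A|^2w^2\varphi^2+2\int w|\varphi||\nabla w||\nabla\varphi|.
\]
For every $\tau>0$, \eqref{Stab} applied to $w\varphi$ gives
\[
\delta\int|\A|^2w^2\varphi^2\leq\int|\nabla(w\varphi)|^2\leq(1+\tau)\int\varphi^2|\nabla w|^2+(1+\tau^{-1})\int w^2|\nabla\varphi|^2 .
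\]
By \eqref{Delta}, $\frac{m-1}{m\delta}(1+\tau)<\frac m{m-1}$ for small $\tau$. Young's inequality then bounds $\int\varphi^2|\nabla w|^2$ by $C\int w^2|\nabla\varphi|^2$, and the last display gives \eqref{Cacc}.
\end{proof}

Finally we recall the monotonicity formula for intrinsic balls.

\begin{lemma}\label{LemMon}
Let $B_R(p)\subset\subset\Sigma$. Then $\vol(B_r(p))/(\omega_mr^m)$ is non--decreasing on $(0,R)$ and at least $1$. If it equals $1$ for some $r$, then $\A(p)=0$.
\end{lemma}

\begin{proof}
Assume $x(p)=0$ and write $d=d(p,\cdot)$, so that $|X|\leq|x|\leq d$. If $\gamma$ is Lipschitz, non--increasing and zero near $R$, then \eqref{EqX} gives
\begin{equation}\label{Mon}
m\int\gamma(d)=-\int\gamma'(d)\langle\nabla d,X\rangle\leq-\int\gamma'(d)\,d .
\end{equation}
Hence $V(r)=\vol(B_r(p))$ satisfies $mV\leq rV'$, and the first two claims follow. If $V(r)=\omega_mr^m$, the same holds for all smaller radii, so \eqref{Mon} is an equality for $\gamma(t)=(r-t)_+$. Then $|X|=|x|$, that is $\sigma=0$, on $B_r(p)$. Writing $\Sigma$ near $p$ as the graph of $u$ over $T_p\Sigma$, we get $u=\langle y,Du\rangle$. A smooth function which is homogeneous of degree one is linear.
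\end{proof}

\section{A connectedness inequality for stable hypersurfaces}\label{SectConn}

A function that is close to $0$ on one end of $\Sigma$ and close to $1$ on another is the starting point of \cite{CSZ} and \cite{IR}. The next lemma deals with such a function on a ball. It plays the role that the Poincar\'e inequality of \cite{BG} has for area minimizers, but its constants do not involve the volume of the ball. The proof is an iteration in the manner of De Giorgi; a different iteration of this kind, acting on the tilt of the tangent planes, is used in \cite{Bel}.

\begin{lemma}\label{LemConn}
There is $\kappa=\kappa(m,\delta)>0$ with the following property. Let $B_1(o)\subset\subset\Sigma$ be $\delta$--stable and let $\chi\in W^{1,2}(B_1(o))$ take values in $[0,1]$. If
\[
E:=\int_{B_1(o)}\big(|\nabla\chi|^2+\chi^2(1-\chi)^2\big)\leq\kappa,
\]
then there is $c\in\{0,1\}$ such that $\int_{B_{1/2}(o)}(\chi-c)^2\leq CE$.
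\end{lemma}

\begin{proof}
Assume $x(o)=0$. Set $r_j=\frac12+2^{-j-1}$, $U_j=B_{r_j}(o)$ and $\chi_0=\chi$. Suppose that $\chi_j\in W^{1,2}(U_j)$, with values in $[0,1]$, has been defined, and put
\[
E_j=\int_{U_j}\big(|\nabla\chi_j|^2+\chi_j^2(1-\chi_j)^2\big).
\]
Let $v$ minimize the Dirichlet integral in $\chi_j+W^{1,2}_0(U_j)$. Then $v$ is harmonic, $0\leq v\leq1$, and
\[
\int_{U_j}|\nabla v|^2+\int_{U_j}|\nabla(v-\chi_j)|^2=\int_{U_j}|\nabla\chi_j|^2\leq E_j .
\]
For $\varphi\in W_0^{1,2}(U_j)$ we have $m\int\varphi^2=-2\int\varphi\langle\nabla\varphi,X\rangle$ and $|X|\leq1$, so $\int\varphi^2\leq\int|\nabla\varphi|^2$. Therefore, with $q=v(1-v)$,
\begin{equation}\label{Conn1}
\int_{U_j}(v-\chi_j)^2\leq E_j,\qquad\int_{U_j}\big(q^2+|\nabla q|^2\big)\leq CE_j .
\end{equation}

Take $\eta\in\mathrm{Lip}_c(U_j)$ with $0\leq\eta\leq1$, $\eta=1$ on $U_{j+1}$ and $|\nabla\eta|\leq2^{j+3}$. We apply \eqref{Sob} to $q\eta$, using \eqref{Conn1}, and to $|\nabla v|\eta$, using \eqref{Cacc}. With $\beta=\frac m{m-2}$ this gives
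\begin{equation}\label{Conn2}
\int_{U_{j+1}}q^{2\beta}+\int_{U_{j+1}}|\nabla v|^{2\beta}\leq C(4^jE_j)^\beta .
\end{equation}
Let $T=U_{j+1}\cap\{\frac14<v<\frac34\}$. Since $q\geq\frac3{16}$ on $T$, and $t^2\leq1+t^{2\beta}$, we deduce from \eqref{Conn2} that
\begin{equation}\label{Conn3}
\vol(T)+\int_T|\nabla v|^2\leq C(4^jE_j)^\beta .
\end{equation}

Now define $\chi_{j+1}=\min\{1,(2v-\frac12)_+\}$ on $U_{j+1}$. Outside $T$ this function takes only the values $0$ and $1$, and its gradient vanishes almost everywhere. On $T$ its gradient is $2\nabla v$. Thus \eqref{Conn3} yields
\[
E_{j+1}\leq C(4^jE_j)^\beta .
\]
Since $(m-2)\beta=m$, the inequality $E_j\leq2^{-mj}E$ implies $E_{j+1}\leq C2^{-mj}E^\beta$. If $C\kappa^{\beta-1}\leq2^{-m}$, it follows by induction that $E_j\leq2^{-mj}E$ for all $j$.

Moreover $|\chi_{j+1}-v|\leq\frac43q$, so \eqref{Conn1} gives $\|\chi_{j+1}-\chi_j\|_{L^2(B_{1/2}(o))}\leq C\sqrt{E_j}$. Hence $\chi_j$ converges in $L^2(B_{1/2}(o))$ to a function $\chi_\infty$ with $\|\chi_\infty-\chi\|_{L^2}\leq C\sqrt E$. As $E_j\to0$, we have $\nabla\chi_\infty=0$ and $\chi_\infty(1-\chi_\infty)=0$. An intrinsic ball is connected, so $\chi_\infty$ is identically $0$ or identically $1$.
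\end{proof}

\section{Volume estimates in a halfspace}\label{SectVol}

We now show that a stable hypersurface which has a flat piece at the bottom of a halfspace has the volume of a single sheet around that piece. The tool is the Newtonian potential of a source placed on the flat piece, which has finite energy however large $\Sigma$ is. Green's functions have been used in another way for the stable Bernstein problem in \cite{CL} and \cite{HLW}.

\begin{proposition}\label{PropVol}
Let $x_i:\Sigma_i^m\to\R^{m+1}$ be minimal hypersurfaces, and let $B_{R_i}(o_i)\subset\subset\Sigma_i$ be $\delta$--stable, with $x_i(o_i)=0$ and $R_i\to\infty$. Assume that
\begin{enumerate}
\item[(i)] $\inf_{B_{R_i}(o_i)}\langle x_i,e_{m+1}\rangle\to0$;
\item[(ii)] $x_i$ maps a neighborhood $D_i$ of $o_i$ diffeomorphically onto the graph of a function $u_i:\D_2\to\R$, and $u_i\to0$ in $C^k(\D_2)$ for every $k$.
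\end{enumerate}
Then $\limsup_i\vol(B_L(o_i))\leq\omega_mL^m$ for every $L\geq2$.
\end{proposition}

\begin{proof}
We are free to pass to subsequences. Choose positive numbers $\epsilon_i\to0$ such that $|u_i|\leq\epsilon_i$ and $\langle x_i,e_{m+1}\rangle\geq-\epsilon_i$ on $B_{R_i}(o_i)$. Decreasing $R_i$, we may assume that $R_i\leq|\log\epsilon_i|$. Then
\begin{equation}\label{Slow}
R_i^k\epsilon_i^b\to0\qquad\text{for all }k,b>0 .
\end{equation}
We take $i$ large, omit it from most of the notation, and write $B_s=B_s(o_i)$. In particular $D_i\subset B_3$. A smooth radial function on $\R^m$ is a smooth function of $|y|^2$. We regard it also as a function on $\Sigma$, by evaluating it at radius $|x|$.

\medskip
\textbf{Step 1.} \textit{The potential.} Fix a smooth, radial, non--increasing function $f\geq0$ on $\R^m$, supported in $\overline\D_1$ and with integral $1$. Let $\Gamma>0$ be its Newtonian potential, so that $-\Delta_{\R^m}\Gamma=f$. Write $\Gamma=F(|y|^2)$. Then $-2mF'(r^2)$ is the mean value of $f$ on $\D_r$, so $F'<0\leq F''$. By \eqref{EqRad},
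\begin{equation}\label{Super}
-\Delta\Gamma\geq f\qquad\text{on }\Sigma .
\end{equation}
Let $f_i$ be equal to $f$ on $D_i$ and to zero on the rest of $\Sigma$. This is a smooth function, and $\int f_i\to1$. Choose a smooth domain $\Omega$ with $B_{R/2}\subset\Omega\subset\subset B_R$, and solve
\[
-\Delta v=f_i\ \text{ in }\Omega,\qquad v=0\ \text{ on }\partial\Omega .
\]
From now on integrals are over $\Omega$ unless indicated. By \eqref{Super} and the maximum principle,
\begin{equation}\label{vBnd}
0\leq v\leq\Gamma\leq C,\qquad\int|\nabla v|^2=\int f_iv\leq C .
\end{equation}
The outer normal derivative of $v$ is non--positive. Hence Green's formula gives
\begin{equation}\label{Green}
\int v\,(-\Delta\Phi)\leq\int f_i\Phi\qquad\text{for all }0\leq\Phi\in C^\infty(\overline\Omega).
\end{equation}

\medskip
\textbf{Step 2.} \textit{The support function is small where $v$ lives.} Put $h=\langle x,e_{m+1}\rangle+\epsilon$. On $\Omega$ we have $|x|\leq R$ and $0\leq h\leq2R$, while $h\leq2\epsilon$ on $D_i$. Taking $\Phi=R^2-|x|^2$ and $\Phi=h(2R-h)$ in \eqref{Green}, we obtain
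\[
\int v\leq CR^2,\qquad\int v|\nabla h|^2\leq CR\epsilon .
\]
Next take $\Phi=h(R^2-|x|^2)$, for which $-\Delta\Phi=2mh+4\langle\nabla h,X\rangle$. By the Cauchy--Schwarz inequality,
\[
2m\int vh\leq CR^2\epsilon+4R\int v|\nabla h|\leq CR^{5/2}\epsilon^{1/2}.
\]
The horizontal part of $\nu$ has length $|\nabla h|$, so $|\sigma|\leq R|\nabla h|+h+\epsilon$. Using $h^2\leq2Rh$ we conclude that
\begin{equation}\label{SigmaSmall}
P:=\int v\sigma^2\leq CR^4\epsilon^{1/2}.
\end{equation}

\medskip
\textbf{Step 3.} \textit{The potential is Euclidean on the flat piece.} The energy of $v$ is bounded, and the number of dyadic annuli in $B_{R/4}\setminus B_4$ tends to infinity. So there is $\rho=\rho_i\in[4,R/8]$ with
\begin{equation}\label{Pigeon}
\int_{B_{2\rho}\setminus B_\rho}|\nabla v|^2\to0 .
\end{equation}
Let $\eta$ be a cut--off function with $0\leq\eta\leq1$, $\eta=1$ on $B_\rho$, $\eta=0$ outside $B_{2\rho}$ and $|\nabla\eta|\leq1/\rho$. Let $\psi$ be a cut--off function supported in $D_i$, equal to $1$ near the support of $f_i$, and with $|\nabla\psi|\leq C$. We apply Lemma \ref{LemBoch} with $\varphi=\eta(1-\psi)$. Since $|\A|$ is bounded on $D_i$, \eqref{vBnd} gives
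\begin{equation}\label{ABnd}
\int\eta^2|\A|^2|\nabla v|^2\leq C .
\end{equation}
By \eqref{EqX}, $|\nabla\sigma|\leq R|\A|$, and hence $|\nabla(\eta^2\sigma^2)|\leq2R|\sigma|\eta\,(\eta|\A|+|\nabla\eta|)$. Multiply the equation for $v$ by $\eta^2\sigma^2v$ and use \eqref{vBnd} and \eqref{ABnd}:
\[
\int\eta^2\sigma^2|\nabla v|^2=\int f_i\,\sigma^2v-\int v\langle\nabla(\eta^2\sigma^2),\nabla v\rangle\leq CP+CRP^{1/2}.
\]
The right--hand side tends to zero by \eqref{Slow} and \eqref{SigmaSmall}. Together with \eqref{ABnd}, this shows that
\begin{equation}\label{ErrA}
\int\eta^2|\sigma||\A||\nabla v|^2\to0 .
\end{equation}

Now multiply \eqref{EqPoh} by $\eta^2$ and integrate. We have $|X|\leq2\rho$ on $B_{2\rho}$, so the term $\int\langle\nabla\eta^2,Z\rangle$ tends to zero by \eqref{Pigeon}. Using \eqref{ErrA} and \eqref{vBnd} we get
\begin{equation}\label{PohIneq}
-\int f_i\langle X,\nabla v\rangle=\frac{m-2}2\int\eta^2|\nabla v|^2+o(1)\leq\frac{m-2}2\int f_iv+o(1).
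\end{equation}

Identify $D_i$ with $\D_2$. By (ii), \eqref{vBnd} and interior elliptic estimates, along a subsequence $v$ converges in $C^1_{\mathrm{loc}}(\D_2)$ to $\Gamma-g$, where $g\geq0$ is harmonic. Since $f$ is radial, the mean value property of the harmonic functions $g$ and $\langle y,Dg\rangle$ gives
\[
\int_{\R^m}fg=g(0),\qquad\int_{\R^m}f\langle y,Dg\rangle=0 .
\]
On the other hand, \eqref{EqPoh} on the hyperplane $\R^m$, together with $|D\Gamma|=O(|y|^{1-m})$, gives
\[
-\int_{\R^m}f\langle y,D\Gamma\rangle=\frac{m-2}2\int_{\R^m}|D\Gamma|^2=\frac{m-2}2\int_{\R^m}f\Gamma .
\]
In the limit, \eqref{PohIneq} therefore reads $\int_{\R^m} f\Gamma\leq\int_{\R^m} f\Gamma-g(0)$. So $g(0)=0$, and $g\equiv0$ by the maximum principle. Thus the function
\[
\chi=v/\Gamma:\Omega\to[0,1]
\]
tends to $1$ uniformly on the part $D_i'$ of $D_i$ lying over $\overline\D_1$.

\medskip
\textbf{Step 4.} \textit{Energy and mass of $\chi$.} We have $|\nabla v|^2=\Gamma^2|\nabla\chi|^2+\langle\nabla(\chi^2\Gamma),\nabla\Gamma\rangle$. Integrating, and using \eqref{Super} and \eqref{vBnd}, we obtain
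\[
\int\Gamma^2|\nabla\chi|^2=\int f_iv-\int\chi^2\Gamma(-\Delta\Gamma)\leq\int f_iv(1-\chi)\to0 .
\]
On $B_s$ we have $|x|\leq s$, so $\Gamma\geq F(s^2)>0$. Hence
\begin{equation}\label{EnChi}
\int_{B_s}|\nabla\chi|^2\to0\qquad\text{for every fixed }s>0 .
\end{equation}

Let $\xi\geq0$ be a smooth, radial, compactly supported function on $\R^m$ with $\xi=1$ on $\D_s$, and let $\Phi>0$ be the Newtonian potential of $\xi/\Gamma$. As a function of $|y|^2$, $\Phi$ has bounded second derivative. By \eqref{EqRad}, $-\Delta\Phi\geq\xi/\Gamma-C_\xi\sigma^2$ on $\Sigma$, with $C_\xi$ independent of $i$. Then \eqref{Green} and \eqref{SigmaSmall} give
\[
\int_{B_s}\chi\leq\int v\,\frac\xi\Gamma\leq\int f_i\Phi+C_\xi P\longrightarrow\int_{\R^m}f\Phi=\int_{\R^m}\Gamma\,\frac{\xi}{\Gamma}=\int_{\R^m}\xi .
\]
Letting $\xi$ decrease to the characteristic function of $\overline\D_s$, we find
\begin{equation}\label{MassChi}
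\limsup_i\int_{B_s}\chi\leq\omega_ms^m\qquad\text{for every fixed }s>0 .
\end{equation}

\medskip
\textbf{Step 5.} \textit{Conclusion.} Fix $L\geq2$. By Step 3 and \eqref{EnChi}, we can choose integers $N=N_i\to\infty$ so slowly that
\[
\chi>1-N^{-2}\ \text{ on }D_i',\qquad N^4\int_{B_{2L}}|\nabla\chi|^2\to0 .
\]
The intervals $I_k=(1-(k+1)N^{-2},\,1-kN^{-2})$, $1\leq k\leq N$, are disjoint and contained in $[1-2/N,1]$. By \eqref{MassChi}, for one of them the set $B_{2L}\cap\{\chi\in I_k\}$ has volume at most $CL^m/N$.

Let $\Theta:\R\to[0,1]$ be continuous, equal to $0$ to the left of this interval, equal to $1$ to its right, and affine on it. Set $\tilde\chi=\Theta(\chi)$. Then $|\nabla\tilde\chi|\leq N^2|\nabla\chi|$, and so
\[
\int_{B_{2L}}\big(|\nabla\tilde\chi|^2+\tilde\chi^2(1-\tilde\chi)^2\big)\to0 .
\]
Lemma \ref{LemConn}, rescaled to $B_{2L}$, provides $c_i\in\{0,1\}$ with $\int_{B_L}(\tilde\chi-c_i)^2\to0$. Since $\tilde\chi=1$ on $D_i'\subset B_L$ and $\vol(D_i')\geq\omega_m$, we have $c_i=1$ for large $i$. Hence the volume of $B_L\cap\{\tilde\chi=0\}$ tends to zero. On the rest of $B_L$ we have $\chi\geq1-2/N$. Therefore
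\[
\vol(B_L)\leq\Big(1-\frac2N\Big)^{-1}\int_{B_L}\chi+o(1),
\]
and \eqref{MassChi} completes the proof.
\end{proof}

\section{Rigidity results}\label{SectRig}

Two more lemmas are needed for Theorem \ref{MainB}. The first is a version of Allard's theorem for intrinsic balls. We prove it by the blow--up argument of B. White, \cite{Wh}.

\begin{lemma}\label{LemAllard}
Let $\Sigma_i$ be minimal hypersurfaces with $B_{R_i}(o_i)\subset\subset\Sigma_i$ and $R_i\to\infty$. If $\limsup_i\vol(B_L(o_i))\leq\omega_mL^m$ for all large $L$, then $\sup_{B_L(o_i)}|\A|\to0$ for every $L$.
\end{lemma}

\begin{proof}
Suppose that $d(o_i,p_i)\leq s$ and $0<r_i\leq s$ for some fixed $s$. For $L'>2s$, Lemma \ref{LemMon} gives
\[
1\leq\frac{\vol(B_{r_i}(p_i))}{\omega_mr_i^m}\leq\frac{\vol(B_{L'-s}(p_i))}{\omega_m(L'-s)^m}\leq\frac{\vol(B_{L'}(o_i))}{\omega_m(L'-s)^m}.
\]
Letting first $i$ and then $L'$ tend to infinity, we see that
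\begin{equation}\label{Dens}
\vol(B_{r_i}(p_i))/(\omega_mr_i^m)\to1 .
\end{equation}

Assume now that $\sup_{B_L(o_i)}|\A|\geq c>0$ along a subsequence. Let $p_i$ maximize $(2L-d(o_i,\cdot))|\A|$ on $\overline{B_{2L}(o_i)}$. Put $\lambda_i=|\A|(p_i)$ and $s_i=\frac12(2L-d(o_i,p_i))$. Then
\[
\lambda_i\geq c/2,\qquad\lambda_is_i\geq cL/2,\qquad|\A|\leq2\lambda_i\ \text{ on }B_{s_i}(p_i).
\]
Dilate by $\lambda_i$ about $x(p_i)$. By (G), neighborhoods of $p_i$ of a fixed size subconverge smoothly to a minimal graph with $|\A|=1$ at its center. By \eqref{Dens}, small balls about the center have Euclidean volume. This contradicts Lemma \ref{LemMon}.
\end{proof}

The second lemma says that in a halfspace a curvature bound passes from one scale to the next.

\begin{lemma}\label{LemDouble}
There are $\varepsilon_0>0$ and $K>2$, depending only on $m$ and $\delta$, with the following property. Let $B_{Ks}(p)\subset\subset\Sigma$ be $\delta$--stable and let $|e|=1$. Suppose that
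\[
|\A|\leq\frac1s\ \text{ on }B_s(p),\qquad\langle x-x(p),e\rangle\geq-\varepsilon_0s\ \text{ on }B_{Ks}(p).
\]
Then $|\A|\leq\frac1{2s}$ on $B_{2s}(p)$.
\end{lemma}

\begin{proof}
We may assume that $s=1$, $x(p)=0$ and $e=e_{m+1}$. If the lemma is false, there are counterexamples $(\Sigma_i,o_i)$ with $K=i$ and $\varepsilon_0=1/i$. By (G), neighborhoods of $o_i$ subconverge smoothly to a minimal graph through the origin which is contained in $\{x_{m+1}\geq0\}$. By the strong maximum principle this graph lies in $\{x_{m+1}=0\}$. After a fixed dilation, the sequence thus satisfies the hypotheses of Proposition \ref{PropVol}. Lemma \ref{LemAllard} now gives $\sup_{B_2(o_i)}|\A|\to0$, a contradiction.
\end{proof}

\begin{proof}(of Theorem \ref{MainB})
Let $\varepsilon_1=\varepsilon_0/K$ and $s_*=R/(4K)$. Assume first that $h(o)\leq\varepsilon R$, where $\varepsilon\leq\varepsilon_1/(8K)$.

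As in Ekeland's variational principle, \cite{Ek}, let $p$ minimize $h+\varepsilon_1d(o,\cdot)$ on the compact set $\overline{B_{R/2}(o)}$. Since $h(p)>0$, we have $\varepsilon_1d(o,p)\leq h(o)$, and so $d(o,p)\leq s_*/2$. In particular $B_{R/4}(p)\subset B_{R/2}(o)$. By minimality and the triangle inequality,
\[
h\geq h(p)-\varepsilon_1d(p,\cdot)\qquad\text{on }B_{R/4}(p).
\]
Thus $h\geq h(p)-\varepsilon_0s$ on $B_{Ks}(p)$ for every $s\leq s_*$.

The bound $|\A|\leq1/s$ on $B_s(p)$ holds for small $s$, because $\Sigma$ is smooth. By Lemma \ref{LemDouble}, whenever it holds for some $s\leq s_*$, it holds for $2s$. It therefore holds for some $s>s_*$, and so
\begin{equation}\label{Rough}
|\A|\leq1/s_*\qquad\text{on }B_{s_*/2}(o).
\end{equation}

On this ball $\mathrm{Ric}\geq-s_*^{-2}$ and $h$ is positive and harmonic. The gradient estimate of S.--Y. Cheng and S.--T. Yau, \cite{CY}, gives $|\nabla\log h|\leq C/R$ on $B_{s_*/4}(o)$. This proves \eqref{GradEst}. It also shows that $h\leq Ch(o)$ and $|\nabla h|\leq C\varepsilon$ on $B_{s_*/4}(o)$, with $C$ independent of $\varepsilon$. We fix $\varepsilon$ so small that $|\langle\nu,e\rangle|\geq\frac12$ there. By \eqref{Rough}, (G) and interior elliptic estimates, $|\Hess\,h|\leq Ch(o)/R^2$ on $B_{s_*/8}(o)$. Now \eqref{CurvEst} follows from \eqref{Eqh}.

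If instead $h(o)>\varepsilon R$, then \eqref{GradEst} holds because $|\nabla h|\leq1$.
\end{proof}

\begin{proof}(of Theorem \ref{MainA})
Let $\varepsilon_*=\varepsilon/4$, with $\varepsilon$ as in Theorem \ref{MainB}, and fix $q\in\Sigma$. By \eqref{Growth} there is $a\in\R$ such that $\langle x,e\rangle+a>-\frac\varepsilon2d(q,\cdot)$ on $\Sigma$. The function $h=\langle x,e\rangle+a+\frac\varepsilon2R$ is positive on $B_R(q)$, and $h(q)\leq\varepsilon R$ for large $R$. By \eqref{CurvEst}, $|\A|(q)\leq C/R$. Letting $R\to\infty$ we get $\A(q)=0$. Hence $\Sigma$ is complete and totally geodesic, that is, a hyperplane.
\end{proof}

\section{Topological consequences}\label{SectTop}

We use two known facts about a complete minimal hypersurface of finite index in $\R^{m+1}$, $m\geq3$. It is stable outside a compact set, by the argument of D. Fischer--Colbrie, \cite{FC}. It has finitely many ends, by a theorem of P. Li and J. Wang, \cite{LW}.

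\begin{proof}(of Theorem \ref{MainC})
We may assume that $x(o)=0$ and that $h=x_{m+1}+a$ is positive. Let $r=d(o,\cdot)$ and let $\pi:\Sigma\to\R^m$ be the horizontal projection, so that $|\pi|\leq r$. Choose $R_0$ such that $\{r>R_0\}$ is stable. Theorem \ref{MainB}, applied with $\delta=1$ to the balls $B_{r(p)/2}(p)$, shows that on $\{r\geq2R_0\}$
\begin{equation}\label{Ext}
|\nabla\log h|\leq\frac Cr,\qquad\text{and}\qquad|\A|\leq\frac{Ch}{r^2}\ \text{ wherever }h\leq\frac{\varepsilon r}2 .
\end{equation}
Choose a smooth compact domain containing $B_{2R_0}(o)$ whose complement has finitely many components, each unbounded and with exactly one end. Let $\mathcal E$ be one of them.

\medskip
\textbf{Step 1.} \textit{$h$ does not tend to infinity along $\mathcal E$.} Suppose it does. Then $\varphi_t=(1-h/t)_+$ has bounded support in $\mathcal E$. As $h$ is harmonic, integration by parts gives
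\[
\int_{\mathcal E}|\nabla\varphi_t|^2=-\frac1t\int_{\mathcal E}\langle\nabla\varphi_t,\nabla h\rangle\leq\frac1t\,\vol(\partial\mathcal E).
\]
Let $\psi$ be a fixed cut--off function which vanishes near $\partial\mathcal E$ and equals $1$ outside a bounded subset of $\mathcal E$. Applying \eqref{Sob} to $\psi\varphi_t$ and letting $t\to\infty$, we find that $\mathcal E$ has finite volume. But $\mathcal E$ contains arbitrarily large balls, so this contradicts Lemma \ref{LemMon}.

Hence there are points $p_j\in\mathcal E$ with $r(p_j)\to\infty$ and $h(p_j)$ bounded. By \eqref{Ext}, on $B_{r(p_j)/2}(p_j)$ the function $h$ is bounded uniformly in $j$, and $|\nabla h|\to0$. Wherever $|\nabla h|\leq\frac12$, the map $\pi$ is a local diffeomorphism, and a path in $\R^m$ lifts to a path at most $2/\sqrt3$ times as long. So we can lift the segment of length $r(p_j)/4$ which starts at $\pi(p_j)$ and points away from the origin. Its endpoint $q_j\in\mathcal E$ satisfies
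\[
\rho_j:=|\pi(q_j)|\to\infty,\qquad h(q_j)\leq\Lambda,
\]
for some $\Lambda$ independent of $j$.

\medskip
\textbf{Step 2.} \textit{$\mathcal E$ contains an exterior graph.} Let $M$ be a large constant, to be fixed in terms of $m$ and $\Lambda$. Take $j$ so large that $\rho=\rho_j$ is much larger than $M$. Along a lift of a path in $\{|y|\geq\rho\}$ we have $r\geq|y|$, and so $|\nabla\log h|\leq C/|y|$. Since $\Sigma$ is complete, the lift can be continued as long as $h\leq M$.

In particular, the meridians of the sphere $\{|y|=\rho\}$ issuing from $\pi(q_j)$ lift from $q_j$, with $h\leq C\Lambda$ along them. The endpoints of these lifts depend continuously on the meridian and lie in a discrete fiber of $\pi$. They coincide because $\mathbb S^{m-2}$ is connected. Lifting also the radial rays, we obtain a section of $\pi$ over a maximal annulus $\{\rho\leq|y|<\rho^*\}$ on which the height $u$ of the section is less than $M$.

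The function $u$ solves the minimal surface equation, and $|Du|\leq Cu/|y|$. If $\bar u(s)$ is its mean value on $\{|y|=s\}$, then $u\leq C_1\bar u(s)$ on that sphere, with $C_1=C_1(m)$. The flux
\[
\int_{\{|y|=s\}}\frac{\partial_su}{\sqrt{1+|Du|^2}}
\]
does not depend on $s$. Evaluating it at $s=\rho$ shows that its absolute value is at most $C\Lambda\rho^{m-2}$. Therefore
\[
|\bar u'(s)|\leq C\Lambda\rho^{m-2}s^{1-m}+CM^3s^{-3},\qquad\text{and so}\qquad\bar u\leq C_2\Lambda+CM^3\rho^{-2},
\]
with $C_2=C_2(m)$. Take $M\geq2C_1(C_2\Lambda+1)$, and then $j$ so large that $CM^3\rho^{-2}\leq1$. We get $u\leq M/2$, which forces $\rho^*=\infty$.

\medskip
\textbf{Step 3.} \textit{Conclusion.} The image $\mathcal G$ of the section is closed, connected and unbounded, and its boundary in $\Sigma$ is compact. For large $j$ it is contained in $\mathcal E$, since it contains $q_j$ and $r\geq\rho$ on it. As $\mathcal E$ has only one end, $\mathcal E\setminus\mathcal G$ is bounded. Thus, outside a compact set, $\Sigma$ is a finite union of graphs of bounded functions, and $x$ is proper. By \eqref{Ext}, $|\A|\leq CM|y|^{-2}$ on each graph, so $|\A|\in L^m(\Sigma)$.
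\end{proof}

\section{About the extrinsic size of stable hypersurfaces}\label{SectBnd}

Theorem \ref{MainB} also answers Calabi's questions for stable hypersurfaces in a quantitative form.

\begin{proposition}
Let $x:\Sigma^m\to\R^{m+1}$ be a minimal hypersurface, and let $\varepsilon$ be as in Theorem \ref{MainB}.
\begin{enumerate}
\item[(i)] If $B_R(o)\subset\subset\Sigma$ is $\delta$--stable, then $x(B_R(o))$ has diameter at least $R/C$. In particular, if $\Sigma$ is complete and $\delta$--stable outside a compact set, then $x(\Sigma)$ is unbounded.
\item[(ii)] If $\Sigma$ is complete, $\delta$--stable and not a hyperplane, then for all large $R$ the closed convex hull of $x(B_R(o))$ contains the Euclidean ball of radius $\varepsilon R$ about $x(o)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $\ell$ be the diameter and let $e$ be a unit vector tangent to $\Sigma$ at $o$. Applying \eqref{GradEst} to $h=\langle x-x(o),e\rangle+2\ell$ gives $1\leq2C\ell/R$. For the second claim, note that a complete $\Sigma$ is non--compact, so the complement of a compact set contains arbitrarily large balls.

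(ii) Otherwise, for a sequence $R\to\infty$, there are unit vectors $e_R$ such that $h=\langle x-x(o),e_R\rangle+\varepsilon R$ is positive on $B_R(o)$. By \eqref{CurvEst}, $|\A|\leq C/R$ on $B_{R/C}(o)$. Hence $\Sigma$ is a hyperplane.
\end{proof}

\begin{remark}
The linear rate in \eqref{Growth} is the correct one. Indeed, the lower limit there is always at least $-1$, and non--flat complete stable examples exist for $m\geq7$. The assumption \eqref{Delta} is close to optimal. By Example \ref{ExCat}, Theorem \ref{MainA} fails for
\[
\delta=\frac{m-2}m=\Big(\frac{m-1}m\Big)^2-\frac1{m^2}.
\]
We do not know whether it holds for $\frac{m-2}m<\delta\leq\big(\frac{m-1}m\big)^2$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Bel}
C.~Bellettini, \emph{Extensions of Schoen--Simon--Yau and Schoen--Simon theorems via iteration \`a la De Giorgi}, Invent. Math. \textbf{240} (2025), 1--34.

\bibitem{BDG}
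E.~Bombieri, E.~De Giorgi, and E.~Giusti, \emph{Minimal cones and the Bernstein problem}, Invent. Math. \textbf{7} (1969), 243--268.

\bibitem{BDM}
E.~Bombieri, E.~De Giorgi, and M.~Miranda, \emph{Una maggiorazione a priori relativa alle ipersuperfici minimali non parametriche}, Arch. Rational Mech. Anal. \textbf{32} (1969), 255--267.

\bibitem{BG}
E.~Bombieri and E.~Giusti, \emph{Harnack's inequality for elliptic differential equations on minimal surfaces}, Invent. Math. \textbf{15} (1972), 24--46.

\bibitem{CSZ}
H.-D. Cao, Y.~Shen, and S.~Zhu, \emph{The structure of stable minimal hypersurfaces in $\R^{n+1}$}, Math. Res. Lett. \textbf{4} (1997), 637--644.

\bibitem{CY}
S.-Y. Cheng and S.-T. Yau, \emph{Differential equations on Riemannian manifolds and their geometric applications}, Comm. Pure Appl. Math. \textbf{28} (1975), 333--354.

\bibitem{CL}
O.~Chodosh and C.~Li, \emph{Stable minimal hypersurfaces in $\R^4$}, Acta Math. \textbf{233} (2024), 1--31.

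\bibitem{CLMS}
O.~Chodosh, C.~Li, P.~Minter, and D.~Stryker, \emph{Stable minimal hypersurfaces in $\R^5$}, arXiv:2401.01492.

\bibitem{CM1}
T.~H. Colding and W.~P. Minicozzi II, \emph{The Calabi--Yau conjectures for embedded surfaces}, Ann. of Math. (2) \textbf{167} (2008), 211--243.

\bibitem{CM2}
T.~H. Colding and W.~P. Minicozzi II, \emph{Minimal submanifolds confined in space}, arXiv:2605.15031.

\bibitem{CM3}
T.~H. Colding and W.~P. Minicozzi II, \emph{A dichotomy for minimal submanifolds}, arXiv:2607.29502.

\bibitem{dCP}
M.~do Carmo and C.~K. Peng, \emph{Stable complete minimal surfaces in $\R^3$ are planes}, Bull. Amer. Math. Soc. (N.S.) \textbf{1} (1979), 903--906.

\bibitem{Ek}
I.~Ekeland, \emph{On the variational principle}, J. Math. Anal. Appl. \textbf{47} (1974), 324--353.

\bibitem{FC}
D.~Fischer-Colbrie, \emph{On complete minimal surfaces with finite Morse index in three-manifolds}, Invent. Math. \textbf{82} (1985), 121--132.

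\bibitem{FCS}
D.~Fischer-Colbrie and R.~Schoen, \emph{The structure of complete stable minimal surfaces in $3$-manifolds of nonnegative scalar curvature}, Comm. Pure Appl. Math. \textbf{33} (1980), 199--211.

\bibitem{HLW}
H.~Hong, H.~Li, and G.~Wang, \emph{The stable Bernstein theorem in $\R^7$}, arXiv:2609.15720.

\bibitem{IR}
D.~Impera and M.~Rimoldi, \emph{Rigidity results and topology at infinity of translating solitons of the mean curvature flow}, Commun. Contemp. Math. \textbf{19} (2017), 1750002.

\bibitem{JX}
L.~P. Jorge and F.~Xavier, \emph{A complete minimal surface in $\R^3$ between two parallel planes}, Ann. of Math. (2) \textbf{112} (1980), 203--206.

\bibitem{LT}
P.~Li and L.-F. Tam, \emph{Harmonic functions and the structure of complete manifolds}, J. Differential Geom. \textbf{35} (1992), 359--383.

\bibitem{LW}
P.~Li and J.~Wang, \emph{Minimal hypersurfaces with finite index}, Math. Res. Lett. \textbf{9} (2002), 95--103.

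\bibitem{Maz}
L.~Mazet, \emph{Stable minimal hypersurfaces in $\R^6$}, arXiv:2405.14676.

\bibitem{MS}
J.~H. Michael and L.~M. Simon, \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$}, Comm. Pure Appl. Math. \textbf{26} (1973), 361--379.

\bibitem{Nad}
N.~Nadirashvili, \emph{Hadamard's and Calabi--Yau's conjectures on negatively curved and minimal surfaces}, Invent. Math. \textbf{126} (1996), 457--465.

\bibitem{Pog}
A.~V. Pogorelov, \emph{On the stability of minimal surfaces}, Dokl. Akad. Nauk SSSR \textbf{260} (1981), 293--295.

\bibitem{Ran}
M.~Ranieri, \emph{Minimal hypersurfaces of finite $\delta$-index in $\R^4$ and $\R^5$}, arXiv:2609.14317.

\bibitem{SS}
R.~Schoen and L.~Simon, \emph{Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. \textbf{34} (1981), 741--797.

\bibitem{SY}
R.~Schoen and S.-T. Yau, \emph{Harmonic maps and the topology of stable hypersurfaces and manifolds with non-negative Ricci curvature}, Comment. Math. Helv. \textbf{51} (1976), 333--341.

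\bibitem{TZ}
L.-F. Tam and D.~Zhou, \emph{Stability properties for the higher dimensional catenoid in $\R^{n+1}$}, Proc. Amer. Math. Soc. \textbf{137} (2009), 3451--3461.

\bibitem{Wh}
B.~White, \emph{A local regularity theorem for mean curvature flow}, Ann. of Math. (2) \textbf{161} (2005), 1487--1519.

\end{thebibliography}

\end{document}
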